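\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\law}{\stackrel{\mathcal L}{\Longrightarrow}}
\newcommand{\ov}{\overline}

\begin{document}

\title{A necessary and sufficient condition for the CLT for the range of a
symmetric random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\{S_n\}$ be a symmetric random walk on an infinite countable group with
identity $e$, and let $R_n$ be the number of distinct points it visits in $n$
steps. We show that $R_n$ is asymptotically normal, for some centering and
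scaling, if and only if
\[
 \psi(n)=\sum_{j=1}^n j^2\,P(S_{2j}=e)^2
\]
is slowly varying, in which case $\Var R_n$ is of order $n\psi(n)$. No moment
or regularity conditions are imposed, and the criterion is new even on $\Z$.
We also characterize the symmetric walks for which $R_n$ obeys the weak law of
large numbers. Without symmetry, we prove the CLT for every walk that can
return to its starting point and whose steps generate a finitely generated
group that is not virtually $\Z^d$, $d\le2$.
\end{abstract}

\section{Introduction}

The study of the range of a random walk goes back to Dvoretzky and Erd\H os
\cite{DE}. Let $\{S_n\}$ be a random walk on $\Z^d$, let
\[
 R_n=|\{S_1,\dots,S_n\}|,\qquad r_n=ER_n,\qquad \sigma_n^2=\Var R_n,
\]
and let $\gamma$ be the probability that the walk never returns to its
starting point. They prove that $R_n/r_n\to1$ for simple random walk when
$d\ge2$. The first central limit theorem,
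\begin{equation}\label{clt}
 \frac{R_n-r_n}{\sigma_n}\law\eta,
\end{equation}
where $\eta$ is standard normal, was obtained by Jain and Orey \cite{JO}. They
assume that the walk is strongly transient, that is,
$\sum_j jP(S_j=0)<\infty$, and that $\gamma<1$. (If $\gamma=1$ then $R_n=n$.)
Jain and Pruitt \cite{JP1,JP2} extend (\ref{clt}) to genuinely $d$-dimensional
walks with $d\ge3$ and $\gamma<1$.

In one and two dimensions (\ref{clt}) can fail. For centered planar walks with
finite variance, Le Gall \cite{LG} shows that the limit is a multiple of the
renormalized self-intersection local time of Brownian motion. Le Gall and
Rosen \cite{LR} consider walks for which $S_n/b(n)$ converges to a stable law
of index $\beta$. They obtain a normal limit when $d/\beta\ge3/2$, with a
norming of order
\begin{equation}\label{LRnorm}
 \Big(n\sum_{j\le n}j^2\,b(j)^{-2d}\Big)^{1/2},
\end{equation}
and, under a technical condition, a non-normal limit when $d/\beta<3/2$.
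Functional versions of these results are given by Cygan, Sandri\'c and
\v Sebek \cite{CSS} and by Baccara \cite{Bac}.

This leaves open the question of exactly which walks have an asymptotically
normal range. In the work just described normality is disproved by identifying
a different limit, and this requires the walk to have a scaling limit. A
general walk has none. Less is known on other groups. One always has
$R_n/n\to\gamma$, see Derriennic \cite{De}. Central limit theorems for $R_n$
are proved by Chen, Yan and Zhou \cite{CYZ} on regular trees and by Gilch
\cite{Gi} on free products. Mrazovi\'c, Sandri\'c and \v Sebek \cite{MSS}
prove one for the capacity of the range of simple random walk on groups with
growth of degree at least six.

In this paper we answer the question for all symmetric walks on all countable
groups. Throughout, $\Gamma$ is an infinite countable group with identity $e$,
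$\mu$ is a probability measure whose support generates $\Gamma$ as a group,
and $S_n=\xi_1\cdots\xi_n$, where the $\xi_j$ are independent with law $\mu$.
The walk is symmetric if $\mu(x)=\mu(x^{-1})$ for all $x$. In that case set
\begin{equation}\label{psi}
 q_j=P(S_{2j}=e),\qquad \psi(n)=\sum_{j=1}^n j^2q_j^2 .
\end{equation}

\begin{theorem}\label{T1}
Let $\{S_n\}$ be symmetric. There exist constants $a_n$ and $b_n>0$ such that
\begin{equation}\label{genclt}
 \frac{R_n-a_n}{b_n}\law\eta
\end{equation}
if and only if $\psi$ is slowly varying. In this case the walk is transient,
$\sigma_n^2\asymp n\psi(n)$, and
\begin{equation}\label{fclt}
 \Big\{\frac{R_{[nt]}-r_{[nt]}}{\sigma_n}\,;\,0\le t\le1\Big\}
 \law\{W_t\,;\,0\le t\le 1\}
\end{equation}
in $D[0,1]$, where $W$ is standard Brownian motion.
\end{theorem}

(Here $\asymp$ means that the ratio of the two sides is bounded away from $0$
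and $\infty$ for large $n$.) For symmetric walks attracted to a stable law,
$q_j\asymp b(j)^{-d}$, so the order of $\sigma_n$ agrees with (\ref{LRnorm}).

One step in the proof of necessity gives the corresponding criterion for the
weak law of large numbers.

\begin{theorem}\label{T2}
Let $\{S_n\}$ be symmetric. Then $R_n/r_n\to1$ in probability if and only if
$\sum_{j\le n}q_j$ is slowly varying.
\end{theorem}

The estimates used for sufficiency also apply without symmetry. Let
$G(x)=\sum_{j\ge0}P(S_j=x)$. Recall that a group is virtually $\Z^d$ if it has
a subgroup of finite index isomorphic to $\Z^d$; we allow $d=0$.

\begin{theorem}\label{T3}
Let $\{S_n\}$ be a random walk, not necessarily symmetric, with $\gamma<1$.
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\sum_xG(x)^2G(x^{-1})<\infty$;
\item[(b)] $\Gamma$ has a finitely generated subgroup that is not virtually
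$\Z^d$ for any $d\le2$.
\end{enumerate}
Then (\ref{clt}) holds. Furthermore, $\sigma_n^2/n$ has a limit in
$(0,\infty]$, which is finite if and only if (a) holds.
\end{theorem}

Strong transience is equivalent to $\sum_xG(x)G(x^{-1})<\infty$, so part (a)
improves the theorem of Jain and Orey, already on $\Z$ and $\Z^2$. Part (b)
extends the theorem of Jain and Pruitt to every finitely generated group for
which it can be true: on the excluded groups simple random walk is recurrent,
so (\ref{genclt}) fails by Theorem \ref{T1}. We do not have a necessary and
sufficient condition for an individual non-symmetric walk when (b) fails.

Section \ref{s2} derives Theorem \ref{T1} from five lemmas. Section \ref{s3}
collects facts about return probabilities. In Section \ref{s4} we estimate the
moments of the intersection of two pieces of the path, and in Section \ref{s5}
we compute the covariances that control the variance. The two remaining
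lemmas, and Theorem \ref{T2}, are proved in Sections \ref{s6} and \ref{s7}.
Theorem \ref{T3} is proved in Section \ref{s8}, using a standard heat kernel
bound that we include as an appendix.

\section{Proof of Theorem \ref{T1}}\label{s2}

We write $\|X\|_k=(E|X|^k)^{1/k}$ and $\ov X=X-EX$, and $\mu^j$ for the law of
$S_j$. The letters $c$ and $C$ denote positive constants, which may depend on
$\mu$ and change from line to line. They never depend on $n$ or $k$.

Take the steps $\xi_j$ to be indexed by $\Z$, and define $S_j$ for all
$j\in\Z$ by $S_0=e$, $S_j=S_{j-1}\xi_j$. Then $\{S_{-j}\}_{j\ge0}$ is a random
walk with steps distributed as $\xi_1^{-1}$, independent of $\{S_j\}_{j\ge0}$.
Let $S(a,b]=\{S_j:a<j\le b\}$ and
\[
 I_{m,n}=|S(-m,0]\cap S(0,n]|,\qquad I_n=I_{n,n},\qquad J_n=I_{n,\infty}.
\]
If $\theta_m$ denotes the shift of the sequence of steps, then
\begin{equation}\label{dec}
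 R_{m+n}=R_m+R_n\circ\theta_m-I_{m,n}\circ\theta_m ,
\end{equation}
and the first two terms on the right are independent. For a transient walk let
$Y_n$ be the number of $i\in[1,n]$ such that $S_j\neq S_i$ for all $j>i$, and
let $v_n=\Var Y_n$. Then
\begin{equation}\label{RY}
 R_n=Y_n+J_n\circ\theta_n .
\end{equation}

To avoid questions of parity we express our estimates in terms of
\[
 p_t(x)=\exp(-t)\sum_{j\ge0}\frac{t^j}{j!}\,\mu^j(x),\qquad p(t)=p_t(e),
\]
\[
 g(t)=\int_0^tp(s)\,ds,\qquad \Psi(t)=\int_0^ts^2p(s)^2\,ds .
\]
For a symmetric walk $p$ is decreasing. Consequently
\begin{equation}\label{mono}
 tp(t)\le g(t),\qquad t^3p(t)^2\le3\Psi(t),\qquad \Psi(2t)\le8\Psi(t),
\end{equation}
and
\begin{equation}\label{mono2}
 \Psi(2t)-\Psi(t)\le4t^3p(t)^2 .
\end{equation}
We check in Lemma \ref{Lcomp} that $\Psi(n)\asymp\psi(n)$, and that $\Psi$ is
slowly varying exactly when $\psi$ is.

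The proof has three steps.
\begin{enumerate}
\item If $\Psi$ is slowly varying, the last term in (\ref{dec}) is negligible,
so that $R_n$ behaves like a sum of independent random variables.
\item If (\ref{genclt}) holds then so does the weak law of large numbers, and
this forces $g$ to be slowly varying.
\item Suppose that (\ref{genclt}) holds and $\Psi$ is not slowly varying.
Along suitable $n$, and in suitable units, $\|I_{kn}\|_k$ is at least of order
$k^2$. On the other hand (\ref{dec}) expresses $I_{kn}$ through three nearly
normal variables, and this limits $\|I_{kn}\|_k$ to order $k^{7/4}$.
\end{enumerate}

We begin with bounds that hold for every symmetric walk, transient or
recurrent. They are proved in Section \ref{s5}.

\begin{lemma}\label{L1}
Let the walk be symmetric and set $\phi(n)=(n\Psi(n))^{1/2}/g(n)^2$. Then for
all integers $n,k\ge1$,
\[
 r_n\ge cn/g(n),\qquad \sigma_n\le C\phi(n),\qquad \|I_n\|_k\le Ck^2\phi(n).
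\]
\end{lemma}

Step 1 consists of the next two lemmas, proved in Sections \ref{s5} and
\ref{s6} respectively.

\begin{lemma}\label{L2}
If the walk is symmetric and $\Psi$ is slowly varying, then $0<\gamma<1$,
\[
 v_n\ge cn\psi(n),\qquad
 \|J_n\|_2+\|I_n\|_4=o\big((n\psi(n))^{1/2}\big).
\]
\end{lemma}

\begin{lemma}\label{L3}
Consider any random walk with $0<\gamma<1$. If $\|J_n\|_2=o(\sqrt{v_n})$ and
$\|I_n\|_4=O(\sqrt{v_n})$, then $\sigma_n^2\sim v_n$ and (\ref{fclt}) holds.
\end{lemma}

Step 2 rests on the following lemma, proved in Section \ref{s7}.

\begin{lemma}\label{L4}
If the walk is symmetric and $R_n/r_n\to1$ in probability, then $g$ is slowly
varying.
\end{lemma}

The lower bound in step 3 is proved in Section \ref{s4}.

\begin{lemma}\label{L5}
Suppose that the walk is symmetric, $R_n/r_n\to1$ in probability, and $g$ is
slowly varying. For each $K$ there is a $c_K>0$ with the following property.
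For every integer $k\ge1$,
\[
 \|I_{kn}\|_k\ge c_K\,k^2\,\frac{n^2p(n)}{g(n)^2}
\]
for all $n\ge n_0(k,K)$ such that $p(n/2)\le Kp(n)$.
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Suppose that $\psi$ is slowly varying. Lemmas \ref{L2} and \ref{L3} give
transience, (\ref{fclt}), and $\sigma_n^2\ge cn\psi(n)$ for large $n$. The
matching upper bound follows from Lemma \ref{L1}, since $g(n)\ge g(1)$.

Conversely, suppose that $\zeta_n:=(R_n-a_n)/b_n\law\eta$. Since $R_n\ge0$ we
must have $a_n/b_n\to\infty$, and hence $R_n/a_n\to1$ in probability. Let
$f(x)$ be the probability that $x$ is visited during $[0,n-1]$, so that
$\sum_xf(x)=r_n$. The probability that both $x$ and $y$ are visited in this
time is at most $f(x)f(x^{-1}y)+f(y)f(y^{-1}x)$. Thus $ER_n^2\le2r_n^2$, and
$R_n/r_n$ is uniformly integrable with mean one. It follows that $a_n\sim r_n$
and $R_n/r_n\to1$ in probability. By Lemma \ref{L4}, $g$ is slowly varying.

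By Chebyshev's inequality $P(|\ov R_n|\le2\sigma_n)\ge3/4$. For large $n$ this
event meets both $\{\zeta_n\ge1/2\}$ and $\{\zeta_n\le-1/2\}$, because
$P(\eta\ge1/2)>1/4$. Therefore $b_n\le4\sigma_n$ and $|a_n-r_n|\le2\sigma_n$,
so that for large $n$
\begin{equation}\label{dom}
 |\ov R_n|\le\sigma_n(2+4|\zeta_n|).
\end{equation}

Assume now that $\Psi$ is not slowly varying. As it is increasing, there is a
$\delta\in(0,1)$ such that $\Psi(2m)\ge(1+\delta)\Psi(m)$ for infinitely many
powers of two $m$. We improve these scales in the manner of P\'olya peaks. By
(\ref{mono}), $\Psi(t)\le tg(t)^2=o(t^{3/2})$. So for each such $m$ we can
choose $n\in\{m,2m,4m,\dots\}$ to maximize $n^{-3/2}\Psi(2n)$. Let $\NN$ be
the infinite set of integers obtained in this way. For $n\in\NN$ and
$k\in\{2,4,8,\dots\}$,
\begin{equation}\label{peak}
 \Psi(2n)\ge(1+\delta)\Psi(n),\qquad \Psi(kn)\le8k^{3/2}\Psi(n).
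\end{equation}
(When $n>m$ the first inequality comes from comparing $n$ with $n/2$. The
second comes from comparing $n$ with $kn/2$ and using (\ref{mono}).)

From here on constants may depend on $\delta$. By (\ref{peak}), (\ref{mono})
and (\ref{mono2}),
\[
 \tfrac13(n/2)^3p(n/2)^2\le\Psi(n)\le4\delta^{-1}n^3p(n)^2,\qquad n\in\NN .
\]
In particular $p(n/2)\le Kp(n)$ on $\NN$, with $K$ depending only on $\delta$.
Moreover, if $x_n=n^2p(n)/g(n)^2$, then
\begin{equation}\label{phik}
 \phi(kn)\le Ck^{5/4}x_n,\qquad n\in\NN,\quad k\in\{2,4,8,\dots\}.
\end{equation}

Fix such a $k$ and put $m=kn$. By (\ref{dec}),
\[
 I_m\circ\theta_m=EI_m+\ov R_m+\ov R_m\circ\theta_m-\ov R_{2m}.
\]
Lemma \ref{L1}, (\ref{dom}) and (\ref{phik}) now show that there is a $C_1$,
independent of $k$, such that for large $n\in\NN$
\[
 X_n:=\frac{I_m\circ\theta_m}{C_1k^{5/4}x_n}
 \le1+|\zeta_m|+|\zeta_m\circ\theta_m|+|\zeta_{2m}| .
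\]
For each $A>0$, convergence in law and the triangle inequality give
\[
 \limsup_{n\in\NN}\|X_n\wedge A\|_k\le1+3\|\eta\|_k\le4\sqrt k .
\]
The truncation can be removed, because $X_n$ is bounded in $L^{k+1}$ by Lemma
\ref{L1} and (\ref{phik}). Together with Lemma \ref{L5} this yields
\[
 c_Kk^2\le\limsup_{n\in\NN}\frac{\|I_{kn}\|_k}{x_n}\le4C_1k^{7/4},
\]
which is false for large $k$. Hence $\Psi$, and so $\psi$, is slowly varying.
\end{proof}

\begin{remark}
For simple random walk on $\Z^d$, $\psi(n)$ is of order $n^2$, $n$, $\log n$
and $1$ for $d=1$, $2$, $3$ and $d\ge4$. Lemma \ref{L1} then bounds
$\sigma_n^2$ by constant multiples of $n$, $n^2/\log^4n$, $n\log n$ and $n$,
which are the known orders. For an example that need not be attracted to any
stable law, take a symmetric $\mu$ on $\Z$ comparable to
$(1+|x|)^{-1-\alpha}$, $0<\alpha<2$. Fourier inversion gives
$q_j\asymp j^{-1/\alpha}$, so the range is asymptotically normal if and only
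if $\alpha\le2/3$.
\end{remark}

\section{Return probabilities of symmetric random walks}\label{s3}

In this section the walk is symmetric. Its transition operator $\Pi$ is then a
self-adjoint contraction of $\ell^2(\Gamma)$. By the spectral theorem, $q_j$
is nonincreasing and $p$ is decreasing and convex. The semigroup property and
the Cauchy--Schwarz inequality give
\begin{equation}\label{ck}
 \sum_xp_s(x)p_t(x)=p(s+t),\qquad p_t(x)\le p(t),\qquad
 \mu^j(x)\le q_{[j/2]} .
\end{equation}

\begin{lemma}\label{Lcomp}
We have $\Psi(n)\asymp\psi(n)$. Each of $\Psi$ and $\psi$ is slowly varying if
and only if $t^3p(t)^2=o(\Psi(t))$. Each of $g$ and $\sum_{j\le n}q_j$ is
slowly varying if and only if $tp(t)=o(g(t))$.
\end{lemma}

\begin{proof}
Let $f$ be bounded, positive and nonincreasing, and let
$F(t)=\int_0^ts^af(s)\,ds$, with $a\ge0$. Then $F(2t)\le2^{a+1}F(t)$ and
\[
 t^{a+1}f(2t)\le F(2t)-F(t)\le2^at^{a+1}f(t).
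\]
Hence $F$ is slowly varying if and only if $t^{a+1}f(t)=o(F(t))$. The same is
true for sums, with other constants.

A Poisson variable of mean $t$ is even and at most $4t$ with probability at
least $1/4$. It is less than $t/2$ with probability at most $\exp(-t/8)$.
Therefore
\[
 \tfrac14\,q_{[2t]}\le p(t)\le q_{[t/4]}+\exp(-t/8).
\]
With the doubling property this gives $\Psi(n)\asymp\psi(n)$ and
$g(n)\asymp\sum_{j\le n}q_j$. It also shows that the two $o(\cdot)$ conditions
are equivalent to their analogues for $q_j$.
\end{proof}

The next lemma produces a small set in which the walk can stay for a long
time. The truncation in its proof is the one used to pass between heat kernel
bounds and Faber--Krahn inequalities; see Grigor'yan \cite{Gr}.

\begin{lemma}\label{Lconf}
Suppose that $\lambda:=4p(t/2)/(tp(t))<1$. There is a set
$\Omega\subset\Gamma$ with $|\Omega|\le4/p(t)$ such that
\[
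 P(S_0,\dots,S_m\in\Omega)\ge(1-\lambda)^m\qquad\text{for all }m\ge0.
\]
\end{lemma}

\begin{proof}
Let $f=p_{t/2}$ and $f_0=(f-p(t)/4)^+$, and let $\Omega$ be the support of
$f_0$. Since $\sum f=1$ and $\sum f^2=p(t)$, we have $|\Omega|\le4/p(t)$ and
\[
 \textstyle\sum f_0^2\ge\sum f^2-\frac12p(t)\sum f=\frac12p(t).
\]
Truncation does not increase the Dirichlet form. So, by the convexity of $p$,
\[
 \langle f_0,(1-\Pi)f_0\rangle\le\langle f,(1-\Pi)f\rangle
 =-p'(t)\le2p(t/2)/t .
\]
Thus the restriction of $\Pi$ to $\Omega$ has largest eigenvalue at least
$1-\lambda$. Take a nonnegative eigenvector for this eigenvalue, and let $x_0$
be a point at which it is maximal. The walk started at $x_0$ stays in $\Omega$
for $m$ steps with probability at least $(1-\lambda)^m$. Now replace $\Omega$
by $x_0^{-1}\Omega$.
\end{proof}

When $p$ is almost constant on $[t,2t]$ the confining set can be taken to be a
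subgroup. This is a form of Fournier's observation \cite{Fo} that near
equality in Young's inequality produces a compact subgroup.

\begin{lemma}\label{Lsub}
If $p(2t)\ge0.999\,p(t)$, there is a subgroup $H$ with $|H|\le2/p(t)$ and
$\mu(\Gamma\setminus H)\le1/t$.
\end{lemma}

\begin{proof}
Define
\[
 d(x)=\Big(1-\frac{p_t(x)}{p(t)}\Big)^{1/2}
 =\frac{\|p_{t/2}(x^{-1}\,\cdot)-p_{t/2}\|_{\ell^2}}{\sqrt{2p(t)}} .
\]
The second expression shows that $d(x^{-1})=d(x)$ and $d(xy)\le d(x)+d(y)$.
Let $\{X_s\}$ be the continuous time walk, for which $X_s$ has law $p_s$, and
let $B=\{d\le1/10\}$. For $s\le t$ we have
$E\,d(X_s)^2=1-p(t+s)/p(t)\le10^{-3}$, and hence
\begin{equation}\label{inB}
 P(X_s\in B)\ge9/10,\qquad 0\le s\le t .
\end{equation}
Taking $s=t$ gives $|B|\ge9/(10p(t))$. On the set $B'=\{d\le1/2\}$ we have
$p_t\ge3p(t)/4$, so $|B'|\le4/(3p(t))<2|B|$.

If $d(x)\le2/5$, then $B$ and $xB$ both lie in $B'$ and must intersect. Hence
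$d(x)\le1/5$. This shows that $H=\{d\le1/5\}$ is a subgroup, and clearly
$B\subset H\subset B'$.

The exit time $\tau$ of $X$ from $H$ is exponential with rate
$\alpha=\mu(\Gamma\setminus H)$. If $\tau\le t$ and $X_\tau^{-1}X_t\in H$,
then $X_t\notin H$. By (\ref{inB}) and the strong Markov property,
$\frac9{10}P(\tau\le t)\le\frac1{10}$. Therefore $\alpha t\le1$.
\end{proof}

\section{Moments of intersections of ranges}\label{s4}

We do not assume symmetry in this section, except in the proof of Lemma
\ref{L5}. We need to kill the walk at several rates simultaneously. Let
$\{U_j\}_{j\in\Z}$ be independent and uniform on $(0,1)$, independent of the
walk, and let $\theta_m$ shift these as well. For an integer $N\ge1$ put
$\rho_N=N/(N+1)$ and
\[
 T_N=\inf\{j\ge1:U_j>\rho_N\}-1 .
\]
We call $\{S_j\,;\,0\le j\le T_N\}$ the $N$-killed walk. Its Green function is
\begin{equation}\label{GN}
 G_N(x)=\sum_{j\ge0}\rho_N^j\,\mu^j(x)
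 =\rho_N^{-1}\int_0^\infty\exp(-t/N)\,p_t(x)\,dt .
\end{equation}
It fails to return to $e$ with probability $\gamma_N=1/G_N(e)$, and it visits
$x$ with probability $h_N(x)=\gamma_NG_N(x)$. For the backward walk the
corresponding functions are $G_N(x^{-1})$ and $h_N(x^{-1})$. When the walk is
transient we also allow $N=\infty$, with $\rho_\infty=1$, and we write
$h=h_\infty$. Note that $P(T_n\ge n)=\rho_n^n\ge1/3$.

The following moment bound is a version of \cite[Lemma 3.1]{LR}.

\begin{lemma}\label{Lkac}
Let $\kappa_n=\sum_xh_n(x)^2$ and $I_n^*=|S(-n,0]\cap S(0,T_n]|$. Then
$\|I_n\|_k$ and $\|I_n^*\|_k$ are at most $9k^2\kappa_n$.
\end{lemma}

\begin{proof}
Order the points $x_1,\dots,x_k$ by their hitting times and use the strong
Markov property. The probability that the $n$-killed walk visits all of them
is at most
\begin{equation}\label{kac}
 \sum_\pi\prod_{i=1}^kh_n\big(x_{\pi(i-1)}^{-1}x_{\pi(i)}\big),
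\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,k\}$ and $x_{\pi(0)}=e$.
The probability that the unkilled walk visits them all by time $n$ is at most
three times (\ref{kac}). The norm of (\ref{kac}) in $\ell^2(\Gamma^k)$ is at
most $k!\,\kappa_n^{k/2}$. The same holds for the backward walk. By
independence and the Cauchy--Schwarz inequality, the $k$-th moments of $I_n$
and $I_n^*$ are at most $9(k!)^2\kappa_n^k$.
\end{proof}

Write $f*f'(y)=\sum_xf(yx^{-1})f'(x)$, and set
\[
 p^*(t)=\sup_xp_t(x),\qquad D(n)=\int_0^\infty(t\wedge n)\,p^*(t)\,dt .
\]

\begin{lemma}\label{LJ}
For every transient walk,
\begin{equation}\label{JD}
 \|J_n\|_2+\|I_n\|_4\le CD(n).
\end{equation}
If $\sum_xG(x)^2G(x^{-1})<\infty$, then
\begin{equation}\label{Jo}
 G_n*G(e)=o(\sqrt n)\qquad\text{and}\qquad\|J_n\|_2=o(\sqrt n).
\end{equation}
\end{lemma}

\begin{proof}
We have
$EJ_n^2=\sum_{x,y}P(x,y\in S(0,\infty))\,P(x,y\in S(-n,0])$.
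Apply (\ref{kac}) to both factors, use the symmetry between $x$ and $y$, and
substitute $y=xz$. Since $h_N\le G_N$ we get
\begin{align}
 EJ_n^2&\le6\sum_{x,z}G(x)G(z)
 \big\{G_n(x^{-1})G_n(z^{-1})+G_n(z^{-1}x^{-1})G_n(z)\big\}\nonumber\\
 &=6\big(G_n*G(e)\big)^2+6\sum_zG(z)G_n(z)\,G_n*G(z^{-1}).\label{J2}
\end{align}
Both $p_s*p_t(y)$ and $\sum_zp_s(z)p_t(z)$ are at most $p^*(s\vee t)$. By
(\ref{GN}), it follows that $G_n*G(y)$ and $\sum_zG(z)G_n(z)$ are at most
\[
 2\int_0^\infty\!\!\int_0^\infty\exp(-s/n)\,p^*(s\vee t)\,ds\,dt\le4D(n).
\]
In particular $\kappa_n\le4D(n)$. Now (\ref{JD}) follows from (\ref{J2}) and
Lemma \ref{Lkac}.

For (\ref{Jo}), note that $\sum_xG_n(x)=n+1$ and $G_n\le G$. For any finite
set $F$, the Cauchy--Schwarz inequality gives
\[
 G_n*G(e)\le\sum_{x\in F}G(x)G(x^{-1})
 +\sqrt{n+1}\,\Big(\sum_{x\notin F}G(x)^2G(x^{-1})\Big)^{1/2}.
\]
This proves the first assertion. Next,
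\begin{equation}\label{conv}
 G_n*G(y)=\sum_{j\ge0}\rho_n^j\sum_{i\ge j}\mu^i(y).
\end{equation}
Hence $G_n*G(y)/(n+1)$ is bounded by $G(y)$ and tends to zero. By dominated
convergence the last sum in (\ref{J2}) is $o(n)$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{L5}]
Let $m=kn$, and take $\Omega$ from Lemma \ref{Lconf} with $t=n$, so that
$\lambda\le4K/n$. By symmetry the sets
\[
 A=\{S_1,\dots,S_{m-1}\},\qquad A'=\{S_{-1},\dots,S_{-(m-1)}\}
\]
are independent and identically distributed. Also $|A\cap A'|\le I_m$. Let $B$
and $B'$ be the events $\{A\subset\Omega\}$ and $\{A'\subset\Omega\}$. For
large $n$, $P(B)\ge\exp(-5Kk)$. By the Cauchy--Schwarz inequality,
\[
 E(I_m\mid B\cap B')\ge\sum_{x\in\Omega}P(x\in A\mid B)^2
 \ge\frac{\big(E(R_{m-1}\mid B)\big)^2}{|\Omega|}.
\]
For fixed $k$, $P(B)$ is bounded away from zero, so the weak law continues to
hold conditionally on $B$. Using Lemma \ref{L1} and the slow variation of $g$,
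we see that for large $n$
\[
 E(R_{m-1}\mid B)\ge r_{m-1}/2\ge ckn/g(n).
\]
By Jensen's inequality,
\[
 \|I_m\|_k\ge P(B)^{2/k}\,E(I_m\mid B\cap B')
 \ge c\exp(-10K)\,k^2\,\frac{n^2p(n)}{g(n)^2}.\qedhere
\]
\end{proof}

\section{Covariances of last visits; proofs of Lemmas \ref{L1} and
\ref{L2}}\label{s5}

Let $Z^N$ be the indicator of the event that the $N$-killed walk does not
return to $e$. Set
\[
 Z_i^N=Z^N\circ\theta_i,\qquad Y_n^N=\sum_{i=1}^nZ_i^N .
\]
Thus $Y_n^\infty=Y_n$. For $x\neq e$ and $j\ge1$ let
$u_j(x)=P(S_j=x;\ S_1,\dots,S_j\ne e)$. Decomposing at the last visit to $e$
gives
\begin{equation}\label{last}
 \mu^j(x)=\sum_{i=1}^j\mu^{j-i}(e)\,u_i(x),\qquad
 \sum_{j\ge1}\rho_N^j\,u_j(x)=h_N(x).
\end{equation}
A walk that reaches $x^{-1}$ and comes back has returned to $e$. Therefore
\begin{equation}\label{hh}
 h_N(x)h_N(x^{-1})\le1-\gamma_N,\qquad x\ne e.
\end{equation}

The next lemma does not require symmetry. The case $M=N=\infty$, on $\Z^d$, is
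the covariance computation of Jain and Pruitt \cite{JP1}. Killing makes it
applicable to recurrent walks. Two different rates are needed in Section
\ref{s8}.

\begin{lemma}\label{Lcov}
Let $L=M\wedge N$. For $j\ge1$,
\begin{equation}\label{cov}
 \Cov(Z_0^M,Z_j^N)=\sum_{x\ne e}\rho_M^j\,u_j(x)\,\beta_{M,N}(x),
\end{equation}
where
\begin{equation}\label{beta}
 \beta_{M,N}(x)=(\gamma_N-\gamma_L)h_M(x^{-1})
 +w_L(x)\big\{h_N(x)-h_L(x)h_M(x^{-1})\big\}
\end{equation}
and
\[
 w_L(x)=\frac{\gamma_Lh_L(x^{-1})}{1-h_L(x)h_L(x^{-1})}\le h_L(x^{-1}).
\]
In particular
\begin{equation}\label{betaNN}
 0\le\beta_{N,N}(x)=\gamma_Nh_N(x)h_N(x^{-1})\,
 \frac{1-h_N(x^{-1})}{1-h_N(x)h_N(x^{-1})}\le\gamma_Nh_N(x)h_N(x^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $A_x$ be the event that the $M$-killed walk visits $x^{-1}$, and $B$ the
event that the $N$-killed walk returns to $e$. Then $1-Z_0^M$ is the indicator
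that the $M$-killed walk returns by time $j$, plus
\[
 \sum_{x\ne e}1_{\{S_j=x;\ S_1,\dots,S_j\ne e;\ T_M\ge j\}}\;
 1_{A_x}\circ\theta_j .
\]
Also $1-Z_j^N=1_B\circ\theta_j$. By independence, (\ref{cov}) holds with
$\beta_{M,N}(x)=\Cov(1_{A_x},1_B)$.

Let $w$ be the probability that the $L$-killed walk reaches $x^{-1}$ without
having returned to $e$. The probability that it returns to $e$ without having
reached $x^{-1}$ is $w'=1-\gamma_L-wh_L(x)$. The identity
$h_L(x^{-1})=w+w'h_L(x^{-1})$ gives $w=w_L(x)$. The strong Markov property at
the first positive time that the walk is in $\{e,x^{-1}\}$ gives
\[
 P(A_x\cap B)=wh_N(x)+w'h_M(x^{-1}).
\]
Subtracting $P(A_x)P(B)=h_M(x^{-1})(1-\gamma_N)$ we obtain (\ref{beta}).
\end{proof}

For a transient walk put $c_j=\Cov(Z_0^\infty,Z_j^\infty)$. By
(\ref{betaNN}), $c_j\ge0$. Hence
\begin{equation}\label{vn}
 \frac{v_n}{n}=\gamma(1-\gamma)+2\sum_{j=1}^{n-1}\Big(1-\frac jn\Big)c_j
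\end{equation}
is nondecreasing in $n$. By (\ref{last}) its limit is
\begin{equation}\label{tau}
 \tau^2=\gamma(1-\gamma)+2\sum_{x\ne e}h(x)\beta_{\infty,\infty}(x)\le\infty .
\end{equation}

\begin{proof}[\bf Proof of Lemma \ref{L1}]
By (\ref{GN}) and (\ref{mono}), $g(n)/3\le G_n(e)\le4g(n)$. Let $\ell(x)$ be
the number of visits to $x$ during $[1,n]$. By the Cauchy--Schwarz inequality,
\[
 n^2\le r_n\,E\sum_x\ell(x)^2\le2nr_n\sum_{j=0}^n\mu^j(e)\le6nr_nG_n(e).
\]
This is the bound on $r_n$.

Let $\tilde p(t)=\exp(-t/n)p(t)$. Split the following integrals at $n$, bound
$p(t)$ by $p(n)$ for $t\ge n$, and use (\ref{mono}), together with the
Cauchy--Schwarz inequality in the first case. This gives
\[
 \int_0^\infty t\,\tilde p(t)\,dt\le C(n\Psi(n))^{1/2},\qquad
 \int_0^\infty t^2\,\tilde p(t)^2\,dt\le C\Psi(n).
\]
By (\ref{GN}) and (\ref{ck}), $\sum_xG_n(x)^2\le4\int_0^\infty t\tilde
p(t)\,dt$. Thus $\kappa_n\le C\phi(n)$, and the bound on $\|I_n\|_k$ follows
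from Lemma \ref{Lkac}.

For $r<s<t$, (\ref{ck}) gives $\sum_xp_r(x)p_s(x)p_t(x)\le p(s)p(t)$.
Consequently
\[
 \sum_xG_n(x)^3\le C\int_0^\infty s\,\tilde p(s)\int_s^\infty\tilde
 p(t)\,dt\,ds\le C\int_0^\infty s^2\,\tilde p(s)^2\,ds\le C\Psi(n).
\]
In the middle step we use the Cauchy--Schwarz inequality and Hardy's
inequality $\int_0^\infty(\int_s^\infty f)^2ds\le4\int_0^\infty s^2f(s)^2ds$.
By Lemma \ref{Lcov} and (\ref{last}),
\[
 \Var Y_n^n\le n\Big(\gamma_n+2\gamma_n\sum_{x\ne e}h_n(x)^3\Big)
 \le2n\gamma_n^4\sum_xG_n(x)^3\le C\phi(n)^2 .
\]
The event $\{T_n\ge n\}$ has probability at least $1/3$, and is independent of
the walk and of $\{U_j\}_{j>n}$. On this event
$Y_n^n=R_n-I_n^*\circ\theta_n$. Hence
$\Var(R_n-I_n^*\circ\theta_n)\le3\Var Y_n^n$. By Lemma \ref{Lkac},
\[
 \sigma_n\le(3\Var Y_n^n)^{1/2}+\|I_n^*\|_2\le C\phi(n).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{L2}]
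By (\ref{ck}) and Lemma \ref{Lcomp},
$p^*(t)=p(t)=o(t^{-3/2}\Psi(t)^{1/2})$. This function is integrable, so
$\gamma>0$. Since $q_1>0$, we have $\gamma<1$. Karamata's theorem
\cite[Section 1.5.6]{BGT} gives $D(n)=o((n\Psi(n))^{1/2})$. The assertion about
$J_n$ and $I_n$ now follows from (\ref{JD}).

Let $m=[n/2]$ and $f=\sum_{j=0}^m\mu^j$. For $x\ne e$, (\ref{last}) gives
$\sum_{j\le m}u_j(x)\ge\gamma f(x)$, and (\ref{betaNN}) gives
\[
 \beta_{\infty,\infty}(x)=\frac{\gamma h(x)^2}{1+h(x)}
 \ge\tfrac12\gamma^3f(x)^2 .
\]
Since $f(e)\le G(e)<\infty$, it follows from (\ref{vn}) that
\[
 \frac{v_n}n\ge\gamma(1-\gamma)+\sum_{j=1}^mc_j
 \ge c\Big(1+\sum_xf(x)^3\Big).
\]
Let $f_l=\sum_{2^l\le j<2^{l+1}}\mu^{2j}$. Then $\sum_xf_l(x)=2^l$ and
$\sum_xf_l(x)^2\ge4^lq_{2^{l+2}}$. By the Cauchy--Schwarz inequality,
$\sum_xf_l(x)^3\ge8^lq_{2^{l+2}}^2$. The function $f$ dominates the sum of the
$f_l$ with $2^{l+2}\le m$. As $q_j$ is nonincreasing,
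\[
 1+\sum_xf(x)^3\ge c\Big(1+\sum_{4\le j\le m}j^2q_j^2\Big)\ge c\psi(n).
 \qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{L3}}\label{s6}

We use the block argument of \cite{JP1,LG}. By (\ref{vn}), $v_n/n$ is positive
and nondecreasing. By (\ref{RY}), $\sigma_n^2\sim v_n$. Since $I_n\le J_n$,
(\ref{dec}) gives $\sigma_{2n}=\sqrt2\,\sigma_n+o(\sqrt{v_n})$. Thus
$v_{2n}\sim2v_n$, and $v_n/n$ is slowly varying.

Let $R_n^*=\max_{j\le n}|\ov R_j|$. From (\ref{dec}) we obtain
\begin{align*}
 \|\ov R_{2n}\|_4&\le\big(2\|\ov R_n\|_4^4+6\sigma_n^4\big)^{1/4}
 +2\|I_n\|_4\le2^{1/4}\|\ov R_n\|_4+C\sqrt{v_n},\\
 \|R_{2n}^*\|_4&\le2^{1/4}\|R_n^*\|_4+\|\ov R_n\|_4+2\|I_n\|_4 .
\end{align*}
Since $\sqrt{v_{2n}}\ge2^{1/2}\sqrt{v_n}$, the first recursion shows that
$\|\ov R_n\|_4/\sqrt{v_n}$ is bounded along the powers of two. The second then
shows the same for $\|R_n^*\|_4/\sqrt{v_n}$. By monotonicity,
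\begin{equation}\label{four}
 \|R_n^*\|_4\le C\sqrt{v_n}\qquad\text{for all }n.
\end{equation}

Fix $k$ and let $l=[n/k]$. Repeated use of (\ref{dec}) gives
\[
 \Big|R_n-\sum_{i=0}^{k-1}R_l\circ\theta_{il}\Big|
 \le k+\sum_{i=1}^{k-1}J_l\circ\theta_{il}.
\]
Therefore the $L^2$ distance between $\ov R_n/\sigma_n$ and
$(k\sigma_l^2)^{-1/2}\sum_{i<k}\ov R_l\circ\theta_{il}$ tends to zero. The
latter is a normalized sum of $k$ independent, identically distributed
variables. By (\ref{four}) and the Berry--Esseen theorem, its distribution
function is within $C/\sqrt k$ of that of $\eta$ for large $n$. Letting
$n\to\infty$ and then $k\to\infty$ we get (\ref{clt}).

For $m\le n$ and all $j\ge0$, (\ref{dec}) shows that
\begin{equation}\label{incr}
 \big|\ov R_{m+j}-\ov R_m-\ov R_j\circ\theta_m\big|
 \le J_n\circ\theta_m+EJ_n .
\end{equation}
The right side does not depend on $j$ and is $o(\sigma_n)$ in $L^2$. Together
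with (\ref{clt}) and $\sigma_{[nt]}^2/\sigma_n^2\to t$, this gives the
convergence of the finite dimensional distributions in (\ref{fclt}). Finally,
divide $[0,n]$ into $k$ intervals of length at most $\lceil n/k\rceil$. By
(\ref{four}) and (\ref{incr}), the probability that $\ov R$ oscillates by more
than $\epsilon\sigma_n$ on one of them has upper limit at most
$C\epsilon^{-4}/k$. This proves tightness. \qed

\section{Proofs of Lemma \ref{L4} and Theorem \ref{T2}}\label{s7}

\begin{proof}[\bf Proof of Lemma \ref{L4}]
We repeatedly use the following consequence of the weak law. If $m\to\infty$
along a sequence on which $P(R_m\le y_m)$ is bounded away from zero, then
eventually $r_m\le2y_m$.

Suppose that $g$ is not slowly varying. By Lemma \ref{Lcomp} there are a
$\delta>0$ and an infinite set $\NN$ of integers on which
$np(n)\ge\delta g(n)$. All limits below are taken along $\NN$.

We first find times at which $p$ is almost constant. On $\NN$ we have
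$p(n/2)\le2g(n)/n\le2p(n)/\delta$. By Lemma \ref{Lconf},
$P(R_{kn}\le4/p(n))$ is bounded away from zero for each fixed $k$. So
eventually $r_{kn}\le8/p(n)$. By Lemma \ref{L1} it follows that, for large
$n$,
\[
 g(kn)\ge2\epsilon_0\,kn\,p(n),
\]
where $\epsilon_0>0$ does not depend on $k$. On the other hand, for
$1\le l<k$,
\[
 g(kn)\le g(n)+ln\,p(n)+kn\,p(ln)\le(\delta^{-1}+l)\,n\,p(n)+kn\,p(ln).
\]
Taking $k$ large we see that, for each fixed $l$, eventually
$p(ln)\ge\epsilon_0p(n)$.

Choose $j$ with $0.999^j<\epsilon_0$ and take $l=2^j$. For large $n$ there
must be a $t\in\{n,2n,\dots,2^{j-1}n\}$ with $p(2t)\ge0.999\,p(t)$. Lemma
\ref{Lsub} and Lemma \ref{L1} then give a subgroup $H=H_n$ with
\[
 |H|\le\frac2{\epsilon_0p(n)}\le\frac{2n}{\epsilon_0\delta g(n)}\le C_0r_n,
 \qquad \alpha:=\mu(\Gamma\setminus H)\le\frac1n .
\]
Since $H$ is finite and the support of $\mu$ generates the infinite group
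$\Gamma$, we have $\alpha>0$. Let $L=\lceil1/\alpha\rceil\ge n$.

We now consider the range at times of order $L$. Fix $k$ and put $m=kL$. The
probability that the first $m$ steps all lie in $H$ tends to $\exp(-k)$.
Hence, eventually,
\begin{equation}\label{flat}
 r_{kL}\le2|H|\le2C_0r_L .
\end{equation}
Next consider the event that exactly one of the first $3m$ steps lies outside
$H$, and that its index is in $(m,2m]$. Its probability,
$m\alpha(1-\alpha)^{3m-1}$, tends to $k\exp(-3k)>0$. If $\xi$ is the
exceptional step, then $S(0,m]\subset H$ and $S(2m,3m]\subset H\xi H$. These
sets are disjoint, so on this event
\[
 R_{3m}\ge R_m+R_m\circ\theta_{2m}.
\]
Applying the weak law to each of the three terms gives
$\liminf r_{3kL}/r_{kL}\ge2$. This holds for every fixed $k$, so
$\liminf r_{3^iL}/r_L\ge2^i$ for every $i$. When $2^i>2C_0$ this contradicts
(\ref{flat}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
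Necessity follows from Lemmas \ref{L4} and \ref{Lcomp}. Conversely, if
$\sum_{j\le n}q_j$ is slowly varying, then $tp(t)=o(g(t))$ by Lemma
\ref{Lcomp}. Hence $\Psi(n)=o(ng(n)^2)$, and Lemma \ref{L1} gives
$\sigma_n=o(n/g(n))=o(r_n)$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{s8}

Suppose first that (a) holds. Then the walk is transient, and
$0<\tau^2<\infty$ by (\ref{betaNN}) and (\ref{tau}). In view of (\ref{RY}) and
(\ref{Jo}), $\sigma_n^2\sim v_n\sim\tau^2n$, and it is enough to show that
$\ov Y_n/\sqrt n\law\tau\eta$. We have no fourth moment bound in this case.
Instead we approximate $Y_n$ by $Y_n^N$. By Lemma \ref{Lcov} and (\ref{last}),
\[
 V_{M,N}:=\sum_{j\ge1}\Cov(Z_0^M,Z_j^N)=\sum_{x\ne e}h_M(x)\beta_{M,N}(x).
\]
We claim that these series converge absolutely, and that
\begin{equation}\label{Vlim}
 V_{N,N},\ V_{N,\infty},\ V_{\infty,N}\longrightarrow V_{\infty,\infty}
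 \qquad\text{as }N\to\infty .
\end{equation}

In each case the second term of (\ref{beta}) is at most $h(x)h(x^{-1})$ in
absolute value, and it converges pointwise to $\beta_{\infty,\infty}(x)$. By
(a) and dominated convergence, its contribution tends to $V_{\infty,\infty}$.
The first term of (\ref{beta}) vanishes except in $V_{N,\infty}$. There its
contribution has absolute value at most $(\gamma_N-\gamma)\,G_N*G(e)$. By
(\ref{conv}),
\[
 0\le\gamma_N-\gamma\le G(e)-G_N(e)=\sum_i(1-\rho_N^i)\mu^i(e)
 \le\frac{G_N*G(e)}{N+1}.
\]
So this contribution tends to zero by (\ref{Jo}), and the claim follows.

For finite $N$, the variable $Z^N$ agrees with a function of
$\{(\xi_j,U_j)\}_{1\le j\le m}$ outside an event of probability $\rho_N^m$.
These approximation errors are summable in $L^2$. The central limit theorem
for such functions of an independent sequence, \cite[Theorem 21.1]{Bi}, gives
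\[
 \frac{Y_n^N-n\gamma_N}{\sqrt n}\law\tau_N\eta,\qquad
 \tau_N^2=\gamma_N(1-\gamma_N)+2V_{N,N}.
\]
By (\ref{Vlim}), $\tau_N\to\tau$. Furthermore,
\[
 \lim_{n\to\infty}\frac{\Var(Y_n^N-Y_n)}n=\Var(Z^N-Z^\infty)
 +2\big(V_{N,N}-V_{N,\infty}-V_{\infty,N}+V_{\infty,\infty}\big).
\]
This tends to zero as $N\to\infty$, by (\ref{Vlim}) and the bound
$\Var(Z^N-Z^\infty)\le\gamma_N-\gamma$. Therefore
$\ov Y_n/\sqrt n\law\tau\eta$.

Now suppose that (b) holds and (a) fails. By Lemma \ref{Lnash} below, the walk
is transient and $D(n)\le C\sqrt n$. For $x\ne e$ write $a=h(x)$ and
$b=h(x^{-1})$. By (\ref{hh}), $2ab\le\sqrt{1-\gamma}\,(a+b)$. Pairing the
terms for $x$ and $x^{-1}$ in (\ref{tau}), and using (\ref{betaNN}), we get
\[
 \tau^2\ge\gamma\sum_{x\ne e}ab\,(a+b-2ab)
 \ge c\sum_{x\ne e}G(x)^2G(x^{-1})=\infty .
\]
Thus $v_n/n\to\infty$. By (\ref{JD}), $\|J_n\|_2+\|I_n\|_4=o(\sqrt{v_n})$.
Lemma \ref{L3} now gives (\ref{clt}) and $\sigma_n^2/n\to\infty$. \qed

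\section{Appendix: a heat kernel bound without symmetry}

The following estimate is well known for symmetric walks; see \cite{Wo}. We
give the usual proof, which combines averaging over balls, as in \cite{CS},
with the argument of Nash \cite{Na}, to make it clear that neither symmetry
nor moments are needed.

\begin{lemma}\label{Lnash}
Under condition (b) of Theorem \ref{T3}, $p^*(t)\le Ct^{-3/2}$ for all $t>0$.
\end{lemma}

\begin{proof}
Some finite subset $Q$ of the support of $\mu$ generates a group containing
the subgroup in (b). This group is not virtually $\Z^d$ for any $d\le2$. By
the theorems of Gromov \cite{Gro}, in the form given in \cite{DW}, and of Bass
\cite{Ba}, the set $B_r$ of its elements of word length at most $r$ satisfies
$|B_r|\ge cr^3$ for all $r>0$.

Let $f$ be a probability on $\Gamma$, and set
\[
 \mathcal E(f)=\sum_y\mu(y)\,\|f(\cdot\,y)-f\|_{\ell^2}^2,\qquad
 f_r=\frac1{|B_r|}\sum_{y\in B_r}f(\cdot\,y).
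\]
Writing each $y\in B_r$ as a word in $Q\cup Q^{-1}$ we see that
$\|f-f_r\|_{\ell^2}^2\le Cr^2\mathcal E(f)$. By Young's inequality,
$\|f_r\|_{\ell^2}^2\le1/|B_r|$. Hence
\[
 \|f\|_{\ell^2}^2\le Cr^2\mathcal E(f)+Cr^{-3}.
\]
Choose $r$ so that the last term is half of the left side. This gives
$\mathcal E(f)\ge c\|f\|_{\ell^2}^{10/3}$.

The function $u(t)=\|p_t\|_{\ell^2}^2$ satisfies
$u'(t)=-\mathcal E(p_t)\le-c\,u(t)^{5/3}$. Therefore $u(t)\le Ct^{-3/2}$.
Finally $p_t(x)=p_{t/2}*p_{t/2}(x)\le u(t/2)$, by the Cauchy--Schwarz
inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bac} M. Baccara, Functional limit theorems for the range of stable
random walks, arXiv:2509.03343.

\bibitem{Ba} H. Bass, The degree of polynomial growth of finitely generated
nilpotent groups, \emph{Proc. London Math. Soc.} 25 (1972), 603--614.

\bibitem{Bi} P. Billingsley, \emph{Convergence of Probability Measures},
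Wiley, 1968.

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular
Variation}, Cambridge University Press, 1987.

\bibitem{CYZ} M.-F. Chen, S.-J. Yan and X.-Y. Zhou, The range of random walk
on trees and related trapping problem, \emph{Acta Math. Appl. Sinica} 13
(1997), 1--16.

\bibitem{CS} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les
groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} 9 (1993),
293--314.

\bibitem{CSS} W. Cygan, N. Sandri\'c and S. \v Sebek, Functional CLT for the
range of stable random walks, \emph{Bull. Malays. Math. Sci. Soc.} 44 (2021).

\bibitem{De} Y. Derriennic, Quelques applications du th\'eor\`eme ergodique
sous-additif, \emph{Ast\'erisque} 74 (1980), 183--201.

\bibitem{DW} L. van den Dries and A. J. Wilkie, Gromov's theorem on groups of
polynomial growth and elementary logic, \emph{J. Algebra} 89 (1984), 349--374.

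\bibitem{DE} A. Dvoretzky and P. Erd\H os, Some problems on random walk in
space, \emph{Proc. Second Berkeley Symp. Math. Statist. Probab.} (1951),
353--367.

\bibitem{Fo} J. J. F. Fournier, Sharpness in Young's inequality for
convolution, \emph{Pacific J. Math.} 72 (1977), 383--397.

\bibitem{Gi} L. A. Gilch, Range of random walks on free products,
arXiv:2009.04520.

\bibitem{Gr} A. Grigor'yan, Heat kernel upper bounds on a complete non-compact
manifold, \emph{Rev. Mat. Iberoamericana} 10 (1994), 395--452.

\bibitem{Gro} M. Gromov, Groups of polynomial growth and expanding maps,
\emph{Publ. Math. IH\'ES} 53 (1981), 53--73.

\bibitem{JO} N. C. Jain and S. Orey, On the range of random walk,
\emph{Israel J. Math.} 6 (1968), 373--380.

\bibitem{JP1} N. C. Jain and W. E. Pruitt, The range of transient random walk,
\emph{J. Analyse Math.} 24 (1971), 369--393.

\bibitem{JP2} N. C. Jain and W. E. Pruitt, Further limit theorems for the
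range of random walk, \emph{J. Analyse Math.} 27 (1974), 94--117.

\bibitem{LG} J.-F. Le Gall, Propri\'et\'es d'intersection des marches
al\'eatoires, I, \emph{Comm. Math. Phys.} 104 (1986), 471--507.

\bibitem{LR} J.-F. Le Gall and J. Rosen, The range of stable random walks,
\emph{Ann. Probab.} 19 (1991), 650--705.

\bibitem{MSS} R. Mrazovi\'c, N. Sandri\'c and S. \v Sebek, Capacity of the
range of random walks on groups, arXiv:2103.04588.

\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic
equations, \emph{Amer. J. Math.} 80 (1958), 931--954.

\bibitem{Wo} W. Woess, \emph{Random Walks on Infinite Graphs and Groups},
Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
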